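\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\nub}{nub}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\He}{\mathcal H}
\newcommand{\tg}[1]{\textbf{#1}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Uniformly admissible totally disconnected groups and Euclidean buildings}
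\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every compactly generated uniformly admissible totally disconnected locally compact group virtually acts properly and cocompactly on a product of a Euclidean space, trees and Bruhat--Tits buildings. We deduce that a non-discrete compactly generated simple group is uniformly admissible if and only if it is a boundary-$2$-transitive group of automorphisms of a tree or a simple algebraic group over a local field.
\end{abstract}

Throughout, ``tdlc group'' means second-countable totally disconnected locally compact Hausdorff group, and irreducible representations are continuous and unitary. A subset is bounded if it has compact closure.

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Thoma proved that a countable group is of type I if and only if it is virtually abelian, in which case its irreducible representations have bounded dimension \cite{Tho68}. The counterpart of bounded dimension for a tdlc group $G$ is \tg{uniform admissibility}: for every compact open subgroup $K$, the number
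$$D_G(K)=\sup_{\pi\in\widehat G}\dim\pi^K$$
is finite. This property implies that $G$ is CCR, hence of type I, and it is the usual route to these conclusions. Bernstein established it for reductive groups over non-Archimedean local fields \cite{Ber74}. For groups acting on trees, the work of Ol'shanskii \cite{Ols77} led Nebbia to conjecture that closed boundary-transitive groups are CCR \cite{Neb99}. Semal turned Ol'shanskii's method into an axiomatic theory for tdlc groups \cite{Sem21} and used it to show that Radu groups are uniformly admissible \cite{Sem22}. Houdayer and Morando have recently proved uniform admissibility for all closed boundary-$2$-transitive groups \cite{HM26}.

These results start from a geometry and arrive at a bound on multiplicities. They leave open whether other groups, with no such geometry, obey similar bounds. Caprace, Kalantar and Monod point out in \cite{CKM23} that a structure theorem comparable to Thoma's is missing for non-discrete groups. They conjecture that type I groups have a cocompact amenable subgroup, and they prove it for hyperbolic groups with a uniform lattice. Their result, like the converse results of \cite{Neb99} and \cite{HM26}, assumes that a tree or a hyperbolic space is given.

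We show that, for compactly generated groups, uniform admissibility produces the geometry. No action, linearity or independence property is assumed. In particular, among simple groups, the examples of Bernstein and of Houdayer and Morando are the only ones.

\subsection{The framework}\label{sec:framework}

Let $G$ be a tdlc group and $a\in G$. Following \cite{BW04}, we set
\begin{gather*}
P_a=\{g\in G\mid (a^{-n}ga^n)_{n\geq0}\text{ is bounded}\},\qquad L_a=P_a\cap P_{a^{-1}},\\
N_a=\overline{\{g\in G\mid a^{-n}ga^n\to1\text{ as }n\to+\infty\}}.
\end{gather*}
These are closed subgroups. We call $P_a$ the \tg{parabolic subgroup} and $L_a$ the \tg{Levi subgroup} of $a$. The group $N_a$ is normal in $P_a$. None of them changes if $a$ is replaced by a positive power, or is multiplied by an element of a compact subgroup normalised by $a$.

A $G$-set $\Omega$ is \tg{of finite type} if it has finitely many orbits and compact open stabilisers. If $\Omega\cong\bigsqcup_sG/K_s$, we put
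$$D_G(\Omega)=\sup_{\pi\in\widehat G}\ \sum_s\dim\pi^{K_s}.$$
The trivial representation shows that $\Omega$ has at most $D_G(\Omega)$ orbits.

\begin{definition}
A tdlc group $A$ is \tg{toral} if it has a compact open normal subgroup $M$ with $A/M\cong\Z^n$ for some $n\geq0$. A \tg{Cartan subgroup} of $G$ is a closed toral subgroup $A$ such that $A=\bigcap_{b\in A}L_b$.
\end{definition}

Here $M$ is the largest compact subgroup of $A$, and the inclusion $A\subseteq\bigcap_{b\in A}L_b$ holds for every toral subgroup.

\subsection{Main results and structure of the paper}

\begin{theoremletter}\label{thmA}
Let $G$ be a compactly generated uniformly admissible tdlc group. Then an open subgroup of finite index of $G$ acts continuously, properly and cocompactly by isometries on a product
$$\R^k\times X_1\times\dots\times X_r\qquad(k,r\geq0),$$
where each $X_i$ is a thick locally finite semi-regular tree, or the Bruhat--Tits building of an absolutely simple group of relative rank at least $2$ over a non-Archimedean local field. The action preserves the factors, is by translations on $\R^k$, and is transitive on pairs of opposite chambers at infinity of $X_1\times\dots\times X_r$. Furthermore, $G=CAC$ for a compact set $C$ and a Cartan subgroup $A$.
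\end{theoremletter}

\begin{theoremletter}\label{thmB}
A non-discrete compactly generated topologically simple tdlc group is uniformly admissible if and only if it is isomorphic to one of the following:
\begin{enumerate}
\item a closed group of automorphisms of a thick locally finite tree which is $2$-transitive on the boundary;
\item the quotient of $\mathbf G(\Bbbk)$ by its centre, where $\Bbbk$ is a non-Archimedean local field and $\mathbf G$ is a simply connected absolutely almost simple $\Bbbk$-group of $\Bbbk$-rank at least $2$.
\end{enumerate}
\end{theoremletter}

The ``if'' part of Theorem \ref{thmB} is the content of \cite{HM26} and \cite{Ber74}. The ``only if'' part is what we prove.

\begin{remark}
Every space in Theorem \ref{thmA} occurs, as one sees by taking direct products of $\Z^k$ with groups from Theorem \ref{thmB}. The same spaces appear in the indiscrete Bieberbach theorem of Caprace and Monod \cite{CM15}, where a CAT(0) space is given in advance. We do not address whether every group acting as in Theorem \ref{thmA} is uniformly admissible, and we do not know whether the theorem holds for all compactly generated CCR groups.
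\end{remark}

Part I contains the representation theory. Its main tool, proved in Section \ref{sec:C}, does not require compact generation.

\begin{theoremletter}\label{thmC}
Let $G$ be a uniformly admissible tdlc group and $a\in G$. Then $P_a$ is cocompact in $G$ and $P_a/N_a$ is uniformly admissible. For every $G$-set $\Omega$ of finite type, the $P_a/N_a$-set $N_a\backslash\Omega$ is of finite type and
$$D_{P_a/N_a}(N_a\backslash\Omega)\leq D_G(\Omega).$$
\end{theoremletter}

The inequality will show that one can pass from $G$ to $P_a/N_a$ only finitely many times before reaching a group in which every element normalises a compact open subgroup. Section \ref{sec:uni} treats such groups by means of positive eigenfunctions. Section \ref{sec:cartan} combines the two results as follows.

\begin{theoremletter}\label{thmD}
Every compactly generated uniformly admissible tdlc group has a Cartan subgroup.
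\end{theoremletter}

Part II is geometric and follows the pattern of the Borel--Tits theory of reductive groups, with Willis's roots \cite{Wil04} in place of algebraic ones. We construct a Tits system in Section \ref{sec:tits}, and we prove Theorems \ref{thmA} and \ref{thmB} in Section \ref{sec:building}. The last step uses the classification of compact totally disconnected Moufang buildings \cite{GKVW12}.

\part{From bounded multiplicities to Cartan subgroups}

\section{Proof of Theorem \ref{thmC}}\label{sec:C}

\subsection{Hecke algebras and polynomial identities}

Let $\He(G)$ be the convolution $*$-algebra of compactly supported measures on $G$ that are bi-invariant under some compact open subgroup. We identify group elements with Dirac masses and write $e_K$ for the Haar probability measure of a compact subgroup $K$. For $K$ compact open, let $\He(G,K)=e_K\He(G)e_K$. For $\Omega=\bigsqcup_sG/K_s$ of finite type, let $\He(G,\Omega)$ be the algebra of matrices whose $(s,s')$ entry lies in $e_{K_s}\He(G)e_{K_{s'}}$. Irreducible representations separate the elements of $\He(G)$. In particular, $x^*x$ is not nilpotent if $x\neq0$.

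We refer to \cite[Chapter 1]{Row80} for polynomial identities. Let $s_m$ be the standard polynomial of degree $m$. By the Amitsur--Levitzki theorem and its converse, $d\times d$ matrices over a field satisfy $s_{2n}$ if and only if $d\leq n$. The next lemma goes back to Godement \cite{God52}.

\begin{lemma}\label{lem:PI}
We have $D_G(\Omega)\leq n$ if and only if $\He(G,\Omega)$ satisfies $s_{2n}$.
\end{lemma}
\begin{proof}
For $\pi$ irreducible, the image of $\He(G,\Omega)$ is weakly dense in the bounded operators of $\bigoplus_s\pi^{K_s}$. A multilinear identity passes to weak closures.
\end{proof}

Hence uniform admissibility passes to open subgroups. It also passes to quotients, by definition.

\begin{lemma}\label{lem:loc}
Let $G$ be uniformly admissible and $V$ a compact open subgroup. Let $Z$ be the centre of $H=\He(G,V)$ and let $0\neq y\in H$. There is an algebraically closed field $\F$, flat as a $Z$-algebra, such that $H\otimes_Z\F\cong M_n(\F)$ with $n\leq D_G(V)$ and $y\otimes1\neq0$.
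\end{lemma}
\begin{proof}
Let $n$ be the largest value of $\dim\pi^V$ over the irreducible $\pi$ with $\pi(y)\neq0$. Take a multilinear central polynomial $f$ for $n\times n$ matrices, with integer coefficients. Its values on $M_n(\C)$ are scalar and not all zero, and it vanishes on smaller matrices. Its values on the ideal $HyH$ act by scalars on every $\pi^V$, so they lie in $Z$. One of them, say $z$, is non-zero, because $HyH$ maps onto $M_n(\C)$. The ring $Z$ is reduced, so $H[z^{-1}]\neq0$.

The algebra $H[z^{-1}]$ satisfies the identities of $n\times n$ matrices, since $\pi(z)=0$ whenever $\dim\pi^V>n$. None of its non-zero quotients satisfies $f$. By the Artin--Procesi theorem, it is an Azumaya algebra of rank $n^2$ over its centre. That centre is $Z[z^{-1}]$, because $z^jx=0$ implies $zx=0$ in $H$. The localisation of $Z[z^{-1}]$ at a minimal prime is a field, and we let $\F$ be its algebraic closure. Finally, $y\otimes1\neq0$ since $z\in HyH$ becomes invertible.
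\end{proof}

\subsection{The Hecke algebra of a Levi subgroup}

Fix $a\in G$ and write $P=P_a$, $L=L_a$, $N=N_a$ and $N^-=N_{a^{-1}}$. For a compact open subgroup $U$, put
$$U_\pm=\bigcap_{n\geq0}a^{\pm n}Ua^{\mp n},\qquad U_0=U_+\cap U_-,\qquad U_{++}=\bigcup_{n\geq0}a^nU_+a^{-n}.$$
The subgroup $U$ is \tg{tidy} for $a$ if $U=U_-U_+$ and $U_{++}$ is closed. We use the following facts from \cite{Wil94} and \cite[Section 3]{BW04}.
\begin{itemize}
\item[(W1)] Every compact open subgroup contains one with $U=U_-U_+$. Tidy subgroups exist, are stable under finite intersections, and are tidy for all non-zero powers of $a$.
\item[(W2)] $P=LN$, and $N\cap L=N^-\cap L$ is the intersection $\nub(a)$ of the tidy subgroups. Thus $P/N\cong L/\nub(a)$.
\item[(W3)] If $U$ is tidy, then $U\cap P=U_+$, $U\cap L=U_0$ and $U_{++}=NU_0$. Hence $U=(U\cap N^-)U_0(U\cap N)$.
\item[(W4)] Let $\gamma$ be an automorphism of a tdlc group $Y$ and let $C\leq Y$ be compact with $\gamma(C)=C$. If $\gamma^n(g)C\to C$ in $Y/C$, then $g\in g'C$ for some $g'$ with $\gamma^n(g')\to1$.
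\end{itemize}
In particular, as $U$ runs over the tidy subgroups, the $a$-invariant groups $U_0/\nub(a)$ form a basis of identity neighbourhoods in $L/\nub(a)$.

Let $U$ be tidy. As in the theory of Bushnell and Kutzko \cite{BK98}, we set
$$L^+=\{l\in L\mid l(U\cap N^-)l^{-1}\subseteq U\text{ and }l^{-1}(U\cap N)l\subseteq U\}.$$
This is a semigroup containing $a$ and $U_0$.

\begin{lemma}\label{lem:pos}
If $C\subseteq L$ is compact, then $a^nC\subseteq L^+$ for all large $n$. The map $t(\varphi)=e_U\varphi e_U$ is an injective homomorphism from the algebra of elements of $\He(L,U_0)$ supported in $L^+$ to $\He(G,U)$.
\end{lemma}
\begin{proof}
The $C$-conjugates of $U\cap N^-$ lie in a compact subset of $N^-$, hence in $a^{-n}U_-a^n$ for large $n$. The groups $a^{-n}(U\cap N)a^n$ decrease to $\nub(a)$, which is normal in $L$. So they eventually lie in the open group $\bigcap_{l\in C}lUl^{-1}$. This proves the first claim.

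Since $e_U=e_{U\cap N^-}e_{U_0}e_{U\cap N}$, we have $e_Ule_Ul'e_U=e_Ule_{U_0}l'e_U$ for $l,l'\in L^+$. Thus $t$ is multiplicative. If $l'\in UlU=UlU_+$, then $l'\in U_+lU_+$ by (W3), and projecting to $P/N$ gives $l'\in U_0lU_0$. Thus $t$ is injective.
\end{proof}

Conjugation by $a$ has finite orbits on $L/U_0$. So every finite subset of $\He(L,U_0)$ commutes with some positive power of $a$.

\begin{lemma}\label{lem:levi}
If $G$ is uniformly admissible, then so is $L/\nub(a)$.
\end{lemma}
\begin{proof}
Let $U$ be tidy, $n=D_G(U)$ and $\varphi_1,\dots,\varphi_{2n}\in\He(L,U_0)$. Choose $j$ such that $a^j$ commutes with the $\varphi_i$ and the $a^j\varphi_i$ are supported in $L^+$. By Lemmas \ref{lem:PI} and \ref{lem:pos},
$$a^{2nj}s_{2n}(\varphi_1,\dots,\varphi_{2n})=s_{2n}(a^j\varphi_1,\dots,a^j\varphi_{2n})=0.$$
Hence $D_L(U_0)\leq n$.
\end{proof}

\subsection{Constant terms}

Keep $U$ tidy and put $T=e_Uae_U$, so that $T^n=e_Ua^ne_U$ by Lemma \ref{lem:pos}. For $x\in\He(G)e_U$, let $\overline x$ be the image of the measure $x$ in $G/U_{++}$. Since $a$ normalises $U_{++}$, it acts on this space on the right, and $\overline{xT}=\overline x\cdot a$. The first part of the next lemma is a form of Jacquet's lemma. The second part is the key to Theorem \ref{thmC}.

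\begin{lemma}\label{lem:const}
\begin{enumerate}
\item If $\overline x=0$, then $xT^n=0$ for large $n$.
\item If $c\in\He(G,U)$ commutes with $T$, then $\overline c=e_{U\cap N^-}\phi$ for a finitely supported $U_+$-invariant measure $\phi$ on the discrete set $P/U_{++}$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. We have $xT^n=xe_{a^nU_+a^{-n}}a^n$. This vanishes if the image of $x$ in $G/a^nU_+a^{-n}$ does. Let $S$ be the support of $x$. For large $n$, the compact set $S^{-1}S\cap U_{++}$ lies in $a^nU_+a^{-n}$. The map $G/a^nU_+a^{-n}\to G/U_{++}$ is then injective on the image of $S$, and the claim follows.

2. The support of $\overline c$ is $UFU_{++}/U_{++}$ for a finite set $F$. From $\overline c\cdot a=T\overline c$ we get $Fa\subseteq UaUF\Lambda$, where $\Lambda=a^jU_+a^{-j}$ and $j$ is large. Put $C=UF\Lambda$. As $a^{-1}\Lambda a\subseteq\Lambda$ and $a^{-1}U_+a\subseteq U$, this compact set satisfies
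$$Ca\subseteq UaC=U_-aC.$$
Let $g\in C$. We find by induction $v_n\in U_-$ such that $a^{-i}v_nga^i\in C$ for $0\leq i\leq n$. Take $v_0=1$. Given $v_n$, choose $u\in U_-$ with $a^{-1}u(a^{-n}v_nga^n)a\in C$ and put $v_{n+1}=a^nua^{-n}v_n$. The conditions for $i\leq n$ persist because $UC=C$. An accumulation point $v$ of $(v_n)$ satisfies $vg\in P$. Therefore $C\subseteq UP$.

The $U$-invariant measure $\overline c$ is thus carried by finitely many $U$-orbits, each of which meets $P/U_{++}$. So $\overline c=e_U\phi$ with $\phi$ as stated, and $e_U\phi=e_{U\cap N^-}\phi$.
\end{proof}

\subsection{The multiplicity inequality}

\begin{proof}[Proof of Theorem \ref{thmC}]
Write $\Omega=\bigsqcup_sG/K_s$. Take points $g_i^{-1}K_{s(i)}$, $1\leq i\leq m$, in distinct $P$-orbits. Let $W_i=P\cap g_i^{-1}K_{s(i)}g_i$ and $L_i=L\cap W_iN$. The compact open subgroup $L_i/\nub(a)$ of $L/\nub(a)$ is the stabiliser of the corresponding point of $N\backslash\Omega$. Let $\sigma$ be an irreducible representation of $L/\nub(a)$ and put $d=\sum_i\dim\sigma^{L_i}$, which is finite by Lemma \ref{lem:levi}. It suffices to prove that $d\leq D_G(\Omega)$. Indeed, for trivial $\sigma$ this bounds $m$, so that $P$ is cocompact, and the general case is the stated inequality. We may assume $d\geq2$.

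\emph{Step 1: choices.} Choose $U$ tidy with $U_0\subseteq\bigcap_iL_i$. The groups $a^n(U\cap N^-)a^{-n}$ decrease to $\nub(a)$. Replacing each $g_i$ by $g_ia^n$ with $n$ large, we may therefore assume that
\begin{equation}\label{eq:absorb}
g_i(U\cap N^-)\subseteq K_{s(i)}\,g_i\nub(a).
\end{equation}
This conjugates $L_i$ by a power of $a$, so it affects neither $d$ nor the inclusion $U_0\subseteq L_i$.

Put $\varepsilon_i=e_{L_i}\in\He(L,U_0)$. By Lemma \ref{lem:PI}, there are $m\times m$ matrices $Y_1,\dots,Y_{2d-2}$, with $(i,i')$ entries in $\varepsilon_i\He(L)\varepsilon_{i'}$, such that $s_{2d-2}(Y_1,\dots,Y_{2d-2})$ has a non-zero entry $\eta$. Let $R$ be the $*$-algebra generated by the $\varepsilon_i$ and the entries of these matrices. Replacing $a$ by a positive power, we assume that $a$ commutes with $R$. Fix $j$ such that $a^j\eta^*\eta$ and all the $a^j\varepsilon_i$ are supported in $L^+$. Finally, put
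$$V=U\cap\bigcap_sK_s,\qquad H=\He(G,V),\qquad D=D_G(V),\qquad h_i=e_{K_{s(i)}}g_ie_U\in H.$$

\emph{Step 2: independence over the centraliser of $T$.} We claim that for all $c_1,\dots,c_m\in e_UHe_U$ commuting with $T$,
\begin{equation}\label{eq:indep}
\sum_{s(i)=s}h_ic_i=0\ \text{ for all }s\quad\Longrightarrow\quad t(a^j\varepsilon_i)\,c_i\,T^D=0\ \text{ for all }i.
\end{equation}
Write $\overline{c_i}=e_{U\cap N^-}\phi_i$ as in Lemma \ref{lem:const}. Since $N$ acts trivially on $P/U_{++}$, the inclusion \eqref{eq:absorb} gives $\overline{h_ic_i}=e_{K_{s(i)}}g_i\phi_i$. This measure is supported in $K_{s(i)}g_iP/U_{++}$, and for fixed $s$ these sets are disjoint. So the hypothesis of \eqref{eq:indep} forces $e_{K_{s(i)}}g_i\phi_i=0$ for each $i$.

This means that $\phi_i$ has total mass zero on every $W_i$-orbit. The groups $W_i$ and $L_i$ have the same orbits in $P/U_{++}$, so $\varepsilon_i\phi_i=0$. As $a^jL_i\subseteq L^+$, we obtain
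$$\overline{t(a^j\varepsilon_i)c_i}=e_Ua^j\varepsilon_ie_{U\cap N^-}\phi_i=e_Ua^j\varepsilon_i\phi_i=0.$$
By Lemma \ref{lem:const}, $t(a^j\varepsilon_i)c_iT^n=0$ for large $n$. In each $\pi^V$, the range of $T^n$ is constant for $n\geq D$. This proves \eqref{eq:indep}.

\emph{Step 3: passage to matrices.} The element $y=(t(a^j\eta^*\eta)T)^D$ is non-zero by Lemma \ref{lem:pos}. Apply Lemma \ref{lem:loc} to it, and use the same symbols for elements of $H$ and their images in $M_n(\F)$. The claim of Step 2 says that the kernel of one $Z$-linear map on $(e_UHe_U)^m$ is contained in the kernel of another. By flatness, it remains true for $c_i\in e_UM_n(\F)e_U$ commuting with $T$.

Since $y\neq0$ and $n\leq D$, the commuting matrices $t(a^j\eta^*\eta)$ and $T$ have a common eigenvector with two non-zero eigenvalues. Let $\lambda\neq0$ be this eigenvalue of $T$ and let $E=\ker(T-\lambda)$. For $\varphi\in R$, the operator
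$$\theta(\varphi)=\lambda^{-l}\,t(a^l\varphi)|_E$$
does not depend on the large integer $l$. This defines a representation $\theta$ of $R$ on $E$ with $\theta(\eta)\neq0$. The matrices $\theta(Y_1),\dots,\theta(Y_{2d-2})$ act on $\bigoplus_i\theta(\varepsilon_i)E$ and violate $s_{2d-2}$. Hence $\sum_i\rk\theta(\varepsilon_i)\geq d$.

Choose a non-zero linear form $\ell$ on $\F^n$ with $\ell T=\lambda\ell$. For $w_i\in E$, the matrices $c_i=w_i\otimes\ell$ lie in $e_UM_n(\F)e_U$ and commute with $T$. By \eqref{eq:indep}, the kernel of
$$E^m\to\bigoplus_se_{K_s}\F^n,\qquad(w_i)_i\mapsto\Big(\sum_{s(i)=s}h_iw_i\Big)_s$$
is contained in $\bigoplus_i\ker\theta(\varepsilon_i)$. Therefore $d\leq\sum_s\rk e_{K_s}$. The endomorphism algebra of $\bigoplus_se_{K_s}\F^n$ is $\He(G,\Omega)\otimes_Z\F$, which satisfies $s_{2D_G(\Omega)}$. So $\sum_s\rk e_{K_s}\leq D_G(\Omega)$.
\end{proof}

\section{Uniscalar groups}\label{sec:uni}

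A tdlc group is \tg{uniscalar} if each of its elements normalises a compact open subgroup. Closed subgroups of such a group are uniscalar, hence unimodular. This section is devoted to the following result.

\begin{theorem}\label{thm:uni}
A compactly generated uniformly admissible uniscalar group has an open toral subgroup of finite index.
\end{theorem}

\subsection{Positive eigenfunctions}

The first difficulty is to produce one element generating an unbounded subgroup. We use cones of positive eigenfunctions, an idea that goes back to Furstenberg \cite{Fur65}; see \cite{Mon20} for the construction of cocompact subgroups when the Hecke algebra is commutative. Here an analytic deformation replaces commutativity.

Let $G$ be a non-compact compactly generated tdlc group, $U$ a compact open subgroup and $o$ the base point of $G/U$. Let $f\in\He(G,U)$ be a symmetric probability measure whose support generates $G$. For a function $h$ on $G/U$, put
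$$Qh(go)=\int h(gso)\,df(s),\qquad (gh)(x)=h(g^{-1}x).$$
Then $Q$ is an irreducible Markov operator of finite range on an infinite set. We need the following facts of Martin theory \cite[Sections 7 and 24]{Woe00}. The set
$$\mathcal K=\{y\geq0\mid Qy=2y,\ y(o)=1\}$$
is non-empty, convex and compact for pointwise convergence, and it consists of strictly positive functions. Every non-negative solution of $Qh=2h$ equals $h_\nu=\int y\,d\nu(y)$ for a unique finite measure $\nu$ carried by the extreme points of $\mathcal K$.

The formula $g\cdot y=gy/\beta(g,y)$, where $\beta(g,y)=y(g^{-1}o)$, defines a continuous action of $G$ on $\mathcal K$. The function $\beta$ is a continuous positive cocycle, equal to $1$ on $U$.

\begin{proposition}\label{prop:martin}
If $G$ is uniformly admissible, then some $y\in\mathcal K$ has a cocompact stabiliser $J$. The character $\chi(p)=y(po)$ of $J$ is non-trivial.
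\end{proposition}
\begin{proof}
Put $H=\He(G,U)$. We have $(fh)(o)=Qh(o)$, so $h\mapsto\frac12fh$ is a continuous affine self-map of the non-empty set $\mathcal K^U$. By the Markov--Kakutani and Krein--Milman theorems, its fixed-point set has an extreme point $h=h_\nu$. The measure $\nu$ is $U$-invariant by uniqueness. For $g$ in the support of $f$, the function $gh$ is bounded by a multiple of $h$. So its representing measure $g_*(\beta(g,\cdot)\nu)$ is bounded by a multiple of $\nu$. It follows that $\nu$ is quasi-invariant and that each $\log(dg_*\nu/d\nu)$ is bounded.

For $z\in\C$, define a representation of $G$ on $L^\infty(\nu)$ by
$$\kappa_z(g)\varphi=\Big(\frac{dg_*\nu}{d\nu}\Big)^{(1+z)/2}\cdot\big(\beta(g,\cdot)^z\varphi\big)\circ g^{-1}.$$
Each $x\in H$ acts on $E=L^\infty(\nu)^U$ by a finite linear combination of such operators. The map $z\mapsto\kappa_z(x)$ is entire for both the $L^1$ and the $L^\infty$ operator norms. For imaginary $z$, the operators $\kappa_z(g)$ are unitary on $L^2(\nu)$. For $z=1$, we have $gh_{\varphi\nu}=h_{(\kappa_1(g)\varphi)\nu}$. Thus $\int\kappa_1(e_Uge_U)\varphi\,d\nu=h_{\varphi\nu}(g^{-1}o)$ for $\varphi\in E$, and by uniqueness
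\begin{equation}\label{eq:sep}
\text{the forms }\varphi\mapsto\int\kappa_1(x)\varphi\,d\nu\quad(x\in H)\quad\text{separate the points of }E.
\end{equation}

We claim that an $L^1$-bounded operator $S$ on $E$ commuting with $\kappa_1(H)$ is scalar. The positive operator $R=\frac12\kappa_1(f)$ fixes $1$ and preserves integrals. If $\psi\in E$ is real and fixed by $R$, then for small $\epsilon$ the functions $h_{(1\pm\epsilon\psi)\nu}$ are non-negative and fixed by $\frac12f$. By extremality of $h$, the function $\psi$ is constant. As $R$ is a contraction of $L^2$, its adjoint has the same fixed vectors. Now $\varphi\mapsto\int S\varphi\,d\nu$ is integration against an element of $E$ fixed by $R^*$, so it is a multiple of the integral. By \eqref{eq:sep}, $S$ is scalar.

Let $\overline H$ be the quotient of $H$ by $\bigcap_{z\in\C}\ker\kappa_z=\bigcap_{z\in i\R}\ker\kappa_z$. It has a separating family of $*$-representations on Hilbert spaces, so it is semiprime. Let $c$ be central in $\overline H$ and expand $\kappa_z(c)=\sum_jS_j(z-1)^j$. If $S_0,\dots,S_{j-1}$ are scalar, then $S_j$ commutes with $\kappa_1(H)$ and is scalar as well. So the centre of $\overline H$ embeds in the ring of entire functions and is a domain.

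By Rowen's theorem, every non-zero ideal of a semiprime algebra with a polynomial identity meets the centre. Hence $\overline H$ is prime. By Posner's theorem, there is an $m$ such that any $m+1$ elements of $\overline H$ are linearly dependent over the centre. Their images under $\kappa_z$ are then dependent over $\C$ for $z$ outside a discrete set, and so for all $z$ by continuity. Thus $\dim\kappa_1(H)\leq m$, and \eqref{eq:sep} gives $\dim E\leq m$.

Continuous $U$-invariant functions separate the $U$-orbits in $\mathcal K$. So the $G$-invariant support of $\nu$ consists of finitely many $U$-orbits, and any of its points $y$ has a cocompact stabiliser $J$. We have $y(px)=\chi(p)y(x)$ for $p\in J$. If $\chi$ were trivial, $y$ would take finitely many values, which contradicts $Qy=2y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uni}}

Let $G$ be as in Theorem \ref{thm:uni}. Each $a\in G$ normalises a compact open subgroup, so $P_a=L_a$ is open. It has finite index by Theorem \ref{thmC}.

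\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item If $G$ is not compact, then an open subgroup of finite index maps continuously onto $\Z$.
\item The kernel of a continuous surjection $G\to\Z$ is compactly generated.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Take $y,J,\chi$ from Proposition \ref{prop:martin} and $a\in J$ with $\chi(a)\neq1$. The groups $L_a$ and $L_a\cap J$ are unimodular, so the compact orbit $L_a\cdot y$ carries an invariant probability measure $\mu$. Then $\omega(g)=\int\log\beta(g,\cdot)\,d\mu$ is a homomorphism $L_a\to\R$ with open kernel. For fixed $g\in L_a$,
$$\beta(a^n,g\cdot y)=\chi(a)^{-n}\,\frac{y(a^ng^{-1}a^{-n}o)}{y(g^{-1}o)},$$
and the fraction takes finitely many values as $n$ varies. Dominated convergence gives $\omega(a)=-\log\chi(a)\neq0$. So the image of $\omega$ is a non-zero finitely generated subgroup of $\R$.

2. Let $G_0$ be the kernel and let $a$ map to $1$. The group $L_a$ is generated by $a$ and a compact set $C\subseteq L_a\cap G_0$. The set $\bigcup_na^nCa^{-n}$ is bounded, since $C$ is covered by finitely many cosets of an $a$-invariant compact open subgroup. It generates $L_a\cap G_0$, which has finite index in $G_0$.
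\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uni}]
Let $R$ be the intersection of the open normal subgroups of $G$. A compactly generated residually discrete group has a compact open normal subgroup \cite[Corollary 4.1]{CM11}, and the discrete quotients of $G$ are virtually abelian \cite{Tho68}. So $G/R$ has a largest compact normal subgroup $G^\flat/R$, which is open. The subgroup $G^\flat$ is invariant under the topological automorphisms of $G$. Every open normal subgroup of $G$ meets it in a subgroup of finite index.

Since $G/G^\flat$ is finitely generated and virtually abelian, repeated use of Lemma \ref{lem:Z}(2) shows that $G^\flat$ is compactly generated. So $G^{\flat\flat}$ is defined. It is open and normal in $G$, hence of finite index in $G^\flat$. Therefore every open normal subgroup of $G^\flat$ has finite index. If an open subgroup of finite index of $G^\flat$ mapped onto $\Z$, the normal core of the kernel would be open and of infinite index. By Lemma \ref{lem:Z}(1), $G^\flat$ is compact.
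\end{proof}

\section{Existence of Cartan subgroups}\label{sec:cartan}

\subsection{Preliminaries}

The existence of $U$ in the next statement is a special case of \cite[Section 4]{SW13}. The rest is Willis's eigenfactor decomposition \cite[Sections 4 and 6]{Wil04}.

\begin{theorem}\label{thm:roots}
Let $A$ be a closed toral subgroup of a tdlc group $G$. There is a compact open subgroup $U$ tidy for all elements of $A$. Put
$$U_0=\bigcap_{b\in A}bUb^{-1},\qquad U_\alpha=\bigcap_{\alpha(b)\geq0}bUb^{-1}$$
for each continuous surjective homomorphism $\alpha:A\to\Z$. The set $\Phi$ of those $\alpha$ with $U_\alpha\neq U_0$ is finite. For $b\in A$, the group $U\cap P_b$ is the product, in a suitable order, of $U_0$ and the $U_\alpha$ with $\alpha\in\Phi$ and $\alpha(b)\geq0$. The same holds for $U\cap L_b$ with the condition $\alpha(b)=0$.
\end{theorem}

The elements of $\Phi$ are the \tg{roots}. An element of $A$ is \tg{regular} if no root vanishes on it.

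We will also use the following observation. Suppose that $g$ normalises a toral group $A$ and lies in $P_b$, with $b\in A$. Then $g$ fixes the image of $b$ in $A/M$, because the sequence $b^{-n}gb^ng^{-1}$ is bounded.

\begin{lemma}\label{lem:toral}
Let $A$ be an open toral subgroup of finite index in a tdlc group $Y$. If $L_b=Y$ for all $b\in A$, then $Y$ is toral.
\end{lemma}
\begin{proof}
We may assume that $A$ is normal. By the observation, $A/M$ is central in $Y/M$. By Schur's theorem, the finitely generated group $Y/M$ has a finite derived subgroup.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $G$ be uniformly admissible, $A$ a Cartan subgroup and $c\in A$ a regular element. Then $A$ is open and of finite index in $L_c$.
\end{lemma}
\begin{proof}
The group $U\cap L_c=U_0$ is compact open in $L_c$ and normalised by $A$. So it lies in $A$, and for $b\in A$ the parabolic subgroup of $b$ in $L_c$ is the open group $L_b\cap L_c$. This group has finite index, by Theorem \ref{thmC} applied to $L_c/\nub(c)$. Let $b_1,\dots,b_n$ generate $A$ modulo $M$, and let $g\in L_c\cap\bigcap_jL_{b_j}$. The stabiliser of $gU_0$ for the conjugation action of $A$ is open and contains a power of each $b_j$, so it has finite index. Hence $g\in\bigcap_{b\in A}L_b=A$.
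\end{proof}

\subsection{Proof of Theorem \ref{thmD}}

\begin{lemma}\label{lem:lift}
Let $G$ be uniformly admissible and $a\in G$. If $\overline L=L_a/\nub(a)$ has a Cartan subgroup $\overline A$, then its preimage $A$ in $L_a$ is a Cartan subgroup of $G$.
\end{lemma}
\begin{proof}
The group $A$ is toral and $A=L_a\cap\bigcap_{b\in A}L_b$. So it suffices to find $a'\in A$ with $L_{a'}=L_a$.

We work in $\overline L$. Let $c\in\overline A$ be regular. By Theorem \ref{thmC}, the spaces $\overline L/P_{c^{\pm1}}$ are compact; let $x^\pm$ be their base points. Choose compact open subgroups $V'\leq V\leq V''$ such that $V'$ and $V''$ are normalised by $a$, and $V=(V\cap P_c)(V\cap P_{c^{-1}})$. The element $a$ permutes the finitely many $V'$-orbits in each space. So there are $j\geq1$ and $v_1,v_2\in V$ with $a^jx^+=v_1x^+$ and $a^jx^-=v_2x^-$. Write $v_1^{-1}v_2=v_+v_-$ with $v_\pm\in V\cap P_{c^{\pm1}}$, and put $v=v_1v_+$. Then $v^{-1}a^j$ fixes $x^+$ and $x^-$, so it lies in $L_c$. By Lemma \ref{lem:regular}, one of its positive powers lies in $\overline A$.

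A lift $a'\in A$ of this power differs from a positive power of $a$ by an element of the preimage of $V''$. That group is compact and normalised by $a$. Hence $L_{a'}=L_a$ in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Put $G_0=G$. If $G_j$ is not uniscalar, choose $a\in G_j$ which normalises no compact open subgroup, and a tidy subgroup $U$ for $a$. After inverting $a$ if necessary, we have $aU_-a^{-1}\subsetneq U_-$. Put $G_{j+1}=P_a/N_a$. By Theorem \ref{thmC}, all the $G_j$ are compactly generated and uniformly admissible. We show that the process stops.

Write $\Hom$ for continuous homomorphisms. Restriction embeds $\Hom(G_j,\R)$ in $\Hom(P_a,\R)$, since $P_a$ is cocompact. The latter space equals $\Hom(G_{j+1},\R)$, since $N_a$ is a union of compact subgroups. The embedding is not onto. Otherwise the quotient of the modular functions of $P_a$ and $G_j$ would extend to a positive character of $G_j$. The compact space $G_j/P_a$ would then carry a relatively invariant measure, which is invariant because its mass is finite. But $a$ maps the compact open set $U_-P_a/P_a$ onto a proper compact open subset of itself. Hence $\dim\Hom(G_j,\R)\geq j$.

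Fix a compact open subgroup $K$ of $G$ and a connected $G$-invariant graph of finite degree $\delta$ on $G/K$. The group $G_j$ is a quotient of a closed subgroup $P^{(j)}$ of $G$, obtained by taking successive preimages. Iterating the inequality of Theorem \ref{thmC} shows that $P^{(j)}$ has at most $D_G(K)$ orbits on $G/K$. Choose a connected set of orbit representatives, and for each neighbour of this set an element of $P^{(j)}$ moving it into the set. These elements number at most $\delta D_G(K)$, and together with the compact vertex stabilisers they generate $P^{(j)}$. Hence $j\leq\delta D_G(K)$.

So some $G_j$ is uniscalar. By Theorem \ref{thm:uni}, it has an open toral subgroup $A$ of finite index. The group $\bigcap_{b\in A}L_b$ is toral by Lemma \ref{lem:toral}. It is a Cartan subgroup of $G_j$, since each of its elements has a positive power in $A$. We conclude by applying Lemma \ref{lem:lift} $j$ times.
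\end{proof}

\part{From Cartan subgroups to buildings}

In this part, $G$ is compactly generated and uniformly admissible, and $A$ is a Cartan subgroup with largest compact subgroup $M$. We take $U$ and $\Phi$ from Theorem \ref{thm:roots}. Then $U\cap A=U_0\subseteq M$. We view the roots as linear forms on $\mathfrak a=(A/M)\otimes\R$.

\section{The Tits system}\label{sec:tits}

\subsection{Preliminaries}

We have $A=\bigcap_{b\in A'}L_b$ for every subgroup $A'$ of finite index in $A$. So an element that commensurates $A$ normalises it. An element of the normaliser acts trivially on $\mathfrak a$ if and only if it lies in every $L_b$, that is, in $A$.

For a continuous surjection $\alpha:A\to\Z$, the group $bU_\alpha b^{-1}$ depends only on $\alpha(b)$. It increases with $\alpha(b)$, and decreases to $U_0$ as $\alpha(b)\to-\infty$. We put
$$N_\alpha=\bigcup_{b\in A}bU_\alpha b^{-1}.$$
This group lies in $P_b$ whenever $\alpha(b)\geq0$. Hence $N_\alpha\cap U=U_\alpha$ by (W3), and $N_\alpha$ is closed. Conjugating into $U$ shows that $N_\alpha\cap A=U_0$. If $\alpha\in\Phi$, the union is strictly increasing, so $U_\alpha$ has infinite index in $N_\alpha$. By (W4),
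\begin{equation}\label{eq:contract}
N_\alpha\subseteq N_bU_0\qquad\text{whenever }\alpha(b)>0.
\end{equation}

Let $\mathfrak c$ be a \tg{chamber}, that is, a component of $\mathfrak a\setminus\bigcup_{\alpha\in\Phi}\ker\alpha$. Let $c\in A$ have its image in $\mathfrak c$. By (W3) and Theorem \ref{thm:roots}, the group
$$B_{\mathfrak c}=AN_c=\langle A,\ N_\alpha\mid\alpha\in\Phi,\ \alpha>0\text{ on }\mathfrak c\rangle$$
depends only on $\mathfrak c$. It is open and of finite index in $P_c$ by Lemma \ref{lem:regular}. So it is closed and cocompact in $G$.

\begin{lemma}\label{lem:radical}
If the image of $b\in A$ lies in $\overline{\mathfrak c}$, then $N_b\subseteq B_{\mathfrak c}$.
\end{lemma}
\begin{proof}
The image of $c'=b^nc$ lies in $\mathfrak c$. By Lemma \ref{lem:pos} applied to $b$, we have $c'^{-1}(U\cap N_b)c'\subseteq U\cap N_b$ for large $n$. So $U\cap N_b\subseteq U\cap P_{c'}\subseteq B_{\mathfrak c}$. The conjugates of $U\cap N_b$ by powers of $b$ cover $N_b$.
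\end{proof}

\subsection{Subgroups of rank one}

For $\alpha\in\Phi$, let $G_\alpha=\langle A,N_\alpha,N_{-\alpha}\rangle$.

\begin{proposition}\label{prop:rankone}
Let $\alpha\in\Phi$. Then $-\alpha\in\Phi$, and $G_\alpha$ acts continuously on a thick locally finite tree $\mathcal T_\alpha$ having two ends $\xi_+,\xi_-$ with the following properties.
\begin{enumerate}
\item The stabiliser of $\xi_\pm$ is $AN_{\pm\alpha}$, and $N_{\pm\alpha}$ is transitive on $\partial\mathcal T_\alpha\setminus\{\xi_\pm\}$.
\item Some $n_\alpha\in G_\alpha$ exchanges $\xi_+$ and $\xi_-$. It normalises $A$ and acts on $\mathfrak a$ as a reflection $s_\alpha$ fixing $\ker\alpha$.
\end{enumerate}
In particular, $G_\alpha=AN_\alpha\sqcup N_\alpha n_\alpha AN_\alpha$.
\end{proposition}
\begin{proof}
Let $A_\alpha$ be the kernel of $\alpha$ in $A$. Choose $b\in A_\alpha$ on which no root other than $\pm\alpha$ vanishes, and a regular $c$ with $\alpha(c)=1$. The group $U^\alpha=U\cap L_b=U_{-\alpha}U_\alpha$ is normalised by $A_\alpha$. It follows from (W3) that $U^\alpha\cap P_{c^{\pm1}}=U_{\pm\alpha}$. Together with (W4), this gives
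\begin{equation}\label{eq:intrinsic}
N_{\pm\alpha}=\{g\in L_b\mid c^{\mp n}gc^{\pm n}\to1\}\,U_0.
\end{equation}
The group $G_\alpha$ is open in $L_b$ and contains $\nub(b)$. So $G_\alpha/\nub(b)$ is uniformly admissible, and $G_\alpha\cap P_{c^{\pm1}}$ is cocompact in $G_\alpha$ by Theorem \ref{thmC}. By (W2), \eqref{eq:intrinsic} and Lemma \ref{lem:regular}, the groups $AN_\alpha$ and $AN_{-\alpha}$ are both cocompact in $G_\alpha$.

The open subgroup $O=A_\alpha U^\alpha$ is commensurated by $c$, and $G_\alpha=\langle O,c\rangle$. So the graph $\mathcal G$ on $G_\alpha/O$ with edges $\{gO,gcO\}$ is connected and locally finite. We have $O\cap AN_{\pm\alpha}=A_\alpha U_{\pm\alpha}$, and $AN_{\pm\alpha}$ is an ascending HNN extension of this subgroup with stable letter $c^{\pm1}$. Its Bass--Serre tree $\mathcal G_\pm$ is a subgraph of $\mathcal G$ containing the line $(c^nO)_{n\in\Z}$. By cocompactness and the \v Svarc--Milnor lemma, both inclusions $\mathcal G_\pm\subseteq\mathcal G$ are quasi-isometries. The tree $\mathcal G_+$ is regular of degree $1+[U_\alpha:c^{-1}U_\alpha c]\geq3$. So $\mathcal G_-$ is not a line, which means that $-\alpha\in\Phi$.

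Let $\xi_\pm=\lim_{n\to\pm\infty}c^nO\in\partial\mathcal G$. In the tree $\mathcal G_\pm$, the group $AN_{\pm\alpha}$ fixes $\xi_\pm$, and $N_{\pm\alpha}$ is transitive on the other ends. Thus $G_\alpha$ is $2$-transitive on $\partial\mathcal G$.

Let $Y$ be the pointwise stabiliser of $\{\xi_+,\xi_-\}$ and $\widehat Y$ its setwise stabiliser, so that $A\subseteq Y$ and $[\widehat Y:Y]=2$. An element of $U_{\mp\alpha}$ fixing $\xi_\pm$ fixes the whole line in $\mathcal G_\mp$, so it lies in $U_0$. As $U^\alpha=U_{-\alpha}U_\alpha$, we get $Y\cap O=A_\alpha$. By stability of quasi-geodesics, the $Y$-orbit of the vertex $O$ stays at bounded distance from the line. So it is a finite union of $\langle c\rangle$-orbits, and $[Y:A]<\infty$.

Hence $\widehat Y$ normalises $A$, and the finite group $\widehat Y/A$ acts faithfully on $\mathfrak a$. It fixes $\ker\alpha$ pointwise, because $G_\alpha\subseteq L_x$ for all $x\in A_\alpha$. So it has order at most $2$. Therefore $Y=A$, and any $n_\alpha\in\widehat Y\setminus Y$ acts as a reflection. The stabiliser of $\xi_\pm$ is $N_{\pm\alpha}Y=AN_{\pm\alpha}$.

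Finally, a compactly generated tdlc group quasi-isometric to a tree acts properly and cocompactly on a locally finite tree \cite[Theorem 3.28]{KM08}. Apply this to the closure of the image of $G_\alpha$ in $\Aut(\mathcal G)$, pass to the minimal subtree, and erase the vertices of degree $2$. The resulting tree $\mathcal T_\alpha$ has its boundary equivariantly homeomorphic to $\partial\mathcal G$.
\end{proof}

\subsection{The Weyl group}

An element $b\in A$ is regular if and only if $[L_b:A]<\infty$. So $\Phi=-\Phi$ does not depend on $U$, and by \eqref{eq:intrinsic} neither do the groups $AN_\alpha$. The normaliser of $A$ therefore permutes the roots and these groups compatibly. Modulo $A$, the element $n_\alpha$ is the only element of $G_\alpha$ that exchanges $AN_\alpha$ and $AN_{-\alpha}$ by conjugation. So the normaliser also permutes the reflections $s_\alpha$.

Let $\mathcal N=\langle A,n_\alpha\mid\alpha\in\Phi\rangle$ and $W=\mathcal N/A$. The group $W$ is generated by a finite conjugation-invariant set of involutions, so it is finite by Dietzmann's lemma. It is a finite reflection group on $\mathfrak a$ whose walls are the hyperplanes $\ker\alpha$. Fix a chamber $\mathfrak c$. It determines the positive roots, the simple roots and the set $S$ of simple reflections. Put
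$$B=B_{\mathfrak c},\qquad G'=\langle A,N_\alpha\mid\alpha\in\Phi\rangle=\langle B,\mathcal N\rangle.$$
The group $G'$ contains $U$ and $B$, so it is open and of finite index in $G$.

\begin{proposition}\label{prop:BN}
The quadruple $(G',B,\mathcal N,S)$ is a Tits system with Weyl group $W$, and $B\cap B_{-\mathfrak c}=A$. For every simple root $\alpha$, we have $B\cup Bn_\alpha B=G_\alpha B$ and $G_\alpha\cap B=AN_\alpha$.
\end{proposition}
\begin{proof}
An element of $B$ which normalises $A$ lies in $P_c$ for every $c\in A$ with image in $\mathfrak c$. So it acts trivially on $\mathfrak a$ and belongs to $A$. This gives $B\cap\mathcal N=A$. It also gives $B\cap B_{-\mathfrak c}=A$, since this intersection lies in $L_c$, which normalises $A$ by Lemma \ref{lem:regular}.

Let $\alpha$ be simple and put $s=n_\alpha$. As $s\notin B$, Proposition \ref{prop:rankone} gives $G_\alpha\cap B=AN_\alpha$. In particular $N_{-\alpha}\not\subseteq B$, so $sBs^{-1}\neq B$.

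Choose $b\in A$ with $\alpha(b)=0$ and $\gamma(b)>0$ for the other positive roots $\gamma$. The group $G_\alpha\subseteq L_b$ normalises $N_b$. By \eqref{eq:contract} and Lemma \ref{lem:radical}, $B=N_bAN_\alpha$. Hence $B\cup BsB=G_\alpha B$, and $sBw\subseteq BsN_\alpha w$ for all $w\in\mathcal N$. If $w^{-1}\alpha$ is positive, this set lies in $BswB$. Otherwise, put $w'=s^{-1}w$, so that $w'^{-1}\alpha$ is positive. Then
$$sN_\alpha w\subseteq G_\alpha w'\subseteq Bw'\cup BsAN_\alpha w'\subseteq BswB\cup BwB.$$
This is the remaining axiom.
\end{proof}

\section{The Euclidean building}\label{sec:building}

\subsection{The building at infinity}

We refer to \cite{AB08} for buildings. Let $\Delta$ be the thick spherical building of the Tits system, with $\Ch(\Delta)=G'/B$. Its standard apartment is the Coxeter complex of $W$ in $\mathfrak a$. The group $G'$ is transitive on pairs of opposite chambers, with stabiliser $A$. For a simple root $\alpha$, the panel $G_\alpha B/B$ is identified with $\partial\mathcal T_\alpha$.

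Each group $G_\alpha B$ is the product of a compact set with $B$. Every standard parabolic subgroup of the Tits system is a finite product of such groups, so it has the same form and is closed. The vertex sets of $\Delta$ are therefore compact and totally disconnected, and the chambers form a closed subset of their product. In other words, $\Delta$ and its irreducible factors $\Delta_1,\dots,\Delta_r$ are compact totally disconnected buildings.

For $\alpha\in\Phi$, consider the half-apartment $\{\alpha\geq0\}$. Its \tg{interior panels} are those not contained in $\ker\alpha$.

\begin{lemma}\label{lem:moufang}
There is a subgroup $N'_\alpha\leq N_\alpha$ with $N_\alpha=N'_\alpha U_0$ which fixes every chamber of every interior panel of $\{\alpha\geq0\}$. It is transitive on the apartments containing this half-apartment, and it acts trivially on each factor $\Delta_j$ to which $\alpha$ does not belong.
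\end{lemma}
\begin{proof}
Choose $b_1,\dots,b_l\in A$, one with image in each of the open faces of $\mathfrak a$ corresponding to the interior panels. Then $\alpha(b_j)>0$ for all $j$. The group $N_{b_j}$ fixes every chamber of its panel. Indeed, after conjugation by $\mathcal N$, that panel is $G_\gamma B/B$ for a simple root $\gamma$, and $N_{b_j}$ is a subgroup of $B$ normalised by $G_\gamma$.

Put $Y_j=N_\alpha\cap N_{b_1}\cap\dots\cap N_{b_j}$ and $Y_0=N_\alpha$. These groups are closed and normalised by $A$. Applying (W4) to conjugation by $b_j^{-1}$ on $Y_{j-1}$ gives $Y_{j-1}=Y_j(Y_{j-1}\cap U_0)$. So $N'_\alpha=Y_l$ satisfies the first assertion.

For transitivity we may assume that $\alpha$ is simple. The apartments containing the half-apartment correspond bijectively to the chambers other than $B$ in the panel $G_\alpha B/B$. These form the set $\partial\mathcal T_\alpha\setminus\{\xi_+\}=N_\alpha\xi_-=N'_\alpha\xi_-$.

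In another factor $\Delta_j$, the group $N'_\alpha$ fixes the standard apartment and all chambers adjacent to it. So it acts trivially there, by Tits's rigidity theorem.
\end{proof}

Thus every $\Delta_i$ of rank at least $2$ is Moufang. We use the following theorem of Grundh\"ofer, Kramer, Van Maldeghem and Weiss \cite{GKVW12}. For the algebraic description and the extension of automorphisms, see also \cite[Chapters 26--28]{Wei09}.

\begin{theorem}\label{thm:GKVW}
An infinite irreducible compact totally disconnected Moufang spherical building of rank at least $2$ is isomorphic, as a topological building, to the building at infinity of the Bruhat--Tits building $X$ of an absolutely simple group over a non-Archimedean local field. Each of its automorphisms is induced by a unique automorphism of $X$.
\end{theorem}

If $\Delta_i$ has rank at least $2$, let $X_i$ be this Bruhat--Tits building. If $\Delta_i$ has rank $1$ and roots $\pm\alpha$, let $X_i=\mathcal T_\alpha$, so that $\Ch(\Delta_i)=\partial X_i$. In the second case, $G'$ and $G_\alpha$ induce the same permutation group on $\Ch(\Delta_i)$ by Lemma \ref{lem:moufang}. In both cases we obtain a homomorphism $G'\to\Aut(X_i)$. Its graph is closed, since both groups act continuously on $\Ch(\Delta_i)$ and $\Aut(X_i)$ acts faithfully. So it is continuous.

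Hence $G'$ acts continuously on $X=X_1\times\dots\times X_r$, whose building at infinity is $\Delta$. Let $G''$ be the type-preserving subgroup. It is open and of finite index.

The group $G''$ contains all the $N'_\alpha$. In higher rank these act as the root groups, which generate a type-preserving group transitive on the chambers of $X_i$ and on pairs of opposite chambers of $\Delta_i$. In rank one, $N'_\alpha$ and $N'_{-\alpha}$ consist of elements fixing a vertex, and they generate a group which is $2$-transitive on $\partial X_i$ and edge-transitive. Since each $N'_\alpha$ acts on a single factor, $G''$ is transitive on the chambers of $X$ and on pairs of opposite chambers of $\Delta$. In particular, the tree factors are semi-regular.

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\Sigma$ be the apartment of $X$ whose boundary is the standard apartment. The group $A$ acts on $\Sigma$ as a discrete group of translations. Let $A_0\supseteq M$ be the kernel of this action.

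Let $b\in A_0$. Its image in $\Aut(X)$ lies in a compact subgroup, so $N_b$ and $N_{b^{-1}}$ act trivially on $X$. No $N_\alpha$ with $\alpha\in\Phi$ preserves $\Sigma$, so \eqref{eq:contract} shows that all roots vanish on $b$. This has two consequences. First, the rank of $A/A_0$ is at least $|S|=\dim\Sigma$, so $A$ is cocompact on $\Sigma$. Second, $A_0$ normalises $U$, and $G'=\langle A,U\rangle\subseteq L_b$ for every $b\in A_0$.

Let $x\in\Sigma$. The orbit map is a homeomorphism from $G'/A$ onto the locally compact space of pairs of opposite chambers. The pairs whose apartment contains $x$ form a compact subset $\Xi_x$, because $X$ is locally finite. The open stabiliser $G'_x$ preserves $\Xi_x$ and has open orbits in it, so these orbits are compact. Therefore $A_0=A\cap G'_x$ is cocompact in $G'_x$.

\emph{The decomposition $G=CAC$.} Fix a vertex $x\in\Sigma$ and a compact set $C_1\subseteq G'$ mapping onto $\Xi_x$. For $g\in G'$, some apartment contains $x$ and $gx$, and it has the form $h\Sigma$ with $h\in C_1$. The set $\Sigma\cap G'x$ is a finite union of $A$-orbits, with representatives $x_j=g_jx$. Hence $g\in C_1AG'_{x_j}g_j$ for some $j$. Each $G'_{x_j}$ is the product of $A_0$ with a compact set, and $G'$ has finite index in $G$. So $G=CAC$ for a compact set $C$.

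\emph{The Euclidean factor.} Put $\R^k=(A_0/M)\otimes\R$. For $x\in\Sigma$, the toral group $(U\cap G'_x)A_0$ is open and cocompact in $G'_x$, hence of finite index. The Levi subgroup of each of its elements contains $G'$. By Lemma \ref{lem:toral}, $G'_x$ is toral. Since $A_0$ is cocompact in it, the natural map $A_0\to\R^k$ has a unique continuous extension to a homomorphism $\lambda_x:G'_x\to\R^k$. This extension has compact kernel, and its image is a lattice. For $x,x'\in\Sigma$, the maps $\lambda_x$ and $\lambda_{x'}$ agree on $G'_x\cap G'_{x'}$, since they agree on the cocompact subgroup $A_0$.

A chamber of $\Sigma$ is a strict fundamental domain for the action of $G''$ on the simply connected complex $X$. So $G''$ is the direct limit of the stabilisers of the faces of that chamber \cite[II.12.21]{BH99}. The $\lambda_x$ therefore define a homomorphism $\lambda:G''\to\R^k$, which is continuous because it is so on an open subgroup. Let $G''$ act on $\R^k$ by translations through $\lambda$. The group $G''$ is cocompact on the locally finite complex $X$, and its vertex stabilisers act properly and cocompactly on $\R^k$. Hence it acts properly and cocompactly on $\R^k\times X$.
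\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The groups of the first kind are uniformly admissible by \cite[Theorem A]{HM26}, and those of the second kind by \cite{Ber74}.

Conversely, let $G$ be non-discrete, compactly generated, topologically simple and uniformly admissible. It has no proper open subgroup of finite index, so $G=G''$ and $G$ is not compact. The homomorphism $\lambda$ has open kernel, so it is trivial. Thus $k=0$ and $r\geq1$. If $r\geq2$, the kernel of the action on $X_2$ would be a proper non-trivial closed normal subgroup, by Lemma \ref{lem:moufang}. So $r=1$. The action on $X_1$ is proper and faithful, and it identifies $G$ with a closed subgroup of $\Aut(X_1)$.

If $X_1$ is a tree, we are in the first case. Otherwise, $G$ contains the subgroup generated by the root groups of $\Delta_1$. This is a closed normal subgroup of $\Aut(X_1)$, namely the image of $\mathbf G(\Bbbk)$ for the simply connected group $\mathbf G$ attached to $X_1$. By simplicity, it equals $G$.
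\end{proof}

\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{GKVW12}
\bibitem[AB08]{AB08} P. Abramenko and K. S. Brown. \emph{Buildings: Theory and Applications}. Graduate Texts in Mathematics 248, Springer, 2008.
\bibitem[Ber74]{Ber74} I. N. Bernstein. All reductive $p$-adic groups are tame. \emph{Funct. Anal. Appl.} 8 (1974), 91--93.
\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.
\bibitem[BK98]{BK98} C. J. Bushnell and P. C. Kutzko. Smooth representations of reductive $p$-adic groups: structure theory via types. \emph{Proc. London Math. Soc.} 77 (1998).
\bibitem[BW04]{BW04} U. Baumgartner and G. A. Willis. Contraction groups and scales of automorphisms of totally disconnected locally compact groups. \emph{Israel J. Math.} 142 (2004).
\bibitem[CKM23]{CKM23} P.-E. Caprace, M. Kalantar and N. Monod. A type I conjecture and boundary representations of hyperbolic groups. \emph{Proc. London Math. Soc.} 127 (2023). arXiv:2110.00190.
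\bibitem[CM11]{CM11} P.-E. Caprace and N. Monod. Decomposing locally compact groups into simple pieces. \emph{Math. Proc. Cambridge Philos. Soc.} 150 (2011).
\bibitem[CM15]{CM15} P.-E. Caprace and N. Monod. An indiscrete Bieberbach theorem: from amenable CAT(0) groups to Tits buildings. \emph{J. \'Ec. polytech. Math.} 2 (2015).
\bibitem[Fur65]{Fur65} H. Furstenberg. Translation-invariant cones of functions on semi-simple Lie groups. \emph{Bull. Amer. Math. Soc.} 71 (1965).
\bibitem[GKVW12]{GKVW12} T. Grundh\"ofer, L. Kramer, H. Van Maldeghem and R. M. Weiss. Compact totally disconnected Moufang buildings. \emph{Tohoku Math. J.} 64 (2012).
\bibitem[God52]{God52} R. Godement. A theory of spherical functions. I. \emph{Trans. Amer. Math. Soc.} 73 (1952).
\bibitem[HM26]{HM26} C. Houdayer and B. Morando. The type I conjecture for locally compact groups acting on trees. arXiv:2611.34793, 2026.
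\bibitem[KM08]{KM08} B. Kr\"on and R. G. M\"oller. Analogues of Cayley graphs for topological groups. \emph{Math. Z.} 258 (2008).
\bibitem[Mon20]{Mon20} N. Monod. Gelfand pairs admit an Iwasawa decomposition. \emph{Math. Ann.} 378 (2020).
\bibitem[Neb99]{Neb99} C. Nebbia. Groups of isometries of a tree and the CCR property. \emph{Rocky Mountain J. Math.} 29 (1999).
\bibitem[Ols77]{Ols77} G. I. Ol'shanskii. Classification of irreducible representations of groups of automorphisms of Bruhat--Tits trees. \emph{Funct. Anal. Appl.} 11 (1977).
\bibitem[Row80]{Row80} L. H. Rowen. \emph{Polynomial Identities in Ring Theory}. Academic Press, 1980.
\bibitem[Sem21]{Sem21} L. Semal. Unitary representations of totally disconnected locally compact groups satisfying Ol'shanskii's factorization. arXiv:2106.05730, 2021.
\bibitem[Sem22]{Sem22} L. Semal. Radu groups acting on trees are CCR. arXiv:2203.04189, 2022.
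\bibitem[SW13]{SW13} Y. Shalom and G. A. Willis. Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem[Tho68]{Tho68} E. Thoma. Eine Charakterisierung diskreter Gruppen vom Typ I. \emph{Invent. Math.} 6 (1968).
\bibitem[Wei09]{Wei09} R. M. Weiss. \emph{The Structure of Affine Buildings}. Annals of Mathematics Studies 168, Princeton University Press, 2009.
\bibitem[Wil94]{Wil94} G. A. Willis. The structure of totally disconnected, locally compact groups. \emph{Math. Ann.} 300 (1994).
\bibitem[Wil04]{Wil04} G. A. Willis. Tidy subgroups for commuting automorphisms of totally disconnected groups: an analogue of simultaneous triangularisation of matrices. \emph{New York J. Math.} 10 (2004). arXiv:math/0302201.
\bibitem[Woe00]{Woe00} W. Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.
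\end{thebibliography}
\end{document}
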